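\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\hall}[1]{H^{#1}_{\mathrm{all}}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\clspan}{\overline{\mathrm{span}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Analytic disjointification on the polydisc]{Analytic disjointification on the polydisc: all finite exponents and failure at $H^\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

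\begin{document}
\begin{abstract}
Rzeszut's analytic disjointification theorem for kernels of $m$ variables is extended from $L^1(\ell^2)$ to $L^p(\ell^q)$ for all $0<p<q<\infty$, with a constant of the optimal order $C^m$. For $q=\infty$ and $p\geq1$, the theorem holds if $m\leq 2$ and fails if $m\geq 4$. The counterexample also shows that Jones' interpolation theorem is false on $\T^n$ for $n\geq 4$: there is an operator bounded on $H^1$ and $H^\infty$ but on no $H^s$ in between.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $\T=\R/\Z$, $\N=\{1,2,\ldots\}$ and $e_n(x)=\exp(2\pi\mathrm{i}\langle n,x\rangle)$. For $I\subseteq\N$ and $0<p<\infty$, consider the subspaces
\begin{align*}
\hall{p}(\T^I)&=\clspan\{e_n: n_j\geq 0\text{ for all }j\},\\
X^p_m(\T^I)&=\clspan\{e_n: n_j\geq 0\text{ for all }j,\ |\supp n|=m\}
\end{align*}
of $L^p(\T^I)$, and let $\hall{\infty}=\hall{1}\cap L^\infty$. We write $X^p_m$ for the analytic Hoeffding subspace $X_m^p(\T^\N)$. A subcouple is \emph{$K$-closed} in a couple if their $K$-functionals are equivalent on it. Equivalently, each splitting $f=g+h$ of an element of its sum can be replaced by a splitting inside the subcouple, with both norms increased by at most a constant factor.

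Let $\HH$ be a separable Hilbert space with norm $|\cdot|$. We regard a family $f=(f_i)_{i\in\N^m}$ of functions $f_i:\T^m\to\HH$ as one function on $\Omega^m$, where $\Omega=\N\times\T$ carries the product of counting and Haar measures. The family is \emph{finite} if only finitely many $f_i$ are nonzero. For $\x\in(\T^\N)^m$ put $\x_i=(x^{(1)}_{i_1},\ldots,x^{(m)}_{i_m})$. Given $0<p\leq q\leq\infty$ with $p<\infty$, and $A\dot\cup B=[1,m]$, define
\[
[f]=[f]_{p,q}=\Big(\int\big\|(|f_i(\x_i)|)_i\big\|_{\ell^q}^p\dd\x\Big)^{1/p},\qquad
\|f\|_A=\|f\|_{L^p(\Omega^A,L^q(\Omega^B,\HH))}.
\]
With $\kappa=\min(p,1)$, the analytic interpolation sum of the latter quasinorms is
\[
\|f\|_\Sigma=\inf\Big\{\Big(\sum_{A\subseteq[1,m]}\|f^A\|_A^\kappa\Big)^{1/\kappa}: f=\sum_Af^A,\ f^A_i\in\hall{p}(\T^m,\HH)\Big\}.
\]
Using $\ell^p\subseteq\ell^q$ in the indices $i_A$ and Jensen's inequality in the variables $x^{(b)}$, $b\in B$, we get
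\begin{equation}\label{easy}
[f]\leq\|f\|_A,\qquad\text{and hence}\qquad [f]\leq\|f\|_\Sigma .
\end{equation}

For $m=1$, the converse combines two classical results. One is the disjointification inequality of Johnson and Schechtman \cite{JS}. The other is the $K$-closedness of Hardy spaces on the circle, which goes back to Jones \cite{Jones}; see also \cite{Pisier,BourgainK}. For general $m$, the decomposition without analyticity is due to Rzeszut \cite{RzJS}, who then proved the following.

\begin{thm}[Rzeszut \cite{Rz}]\label{old}
If $p=1$, $q=2$ and $f_i\in\hall{1}(\T^m,\HH)$, then $\|f\|_\Sigma\leq C_m[f]$, where $C_m$ depends only on $m$.
\end{thm}

That proof is an induction on $m$ based on interpolation of lattice-valued Hardy spaces. We disjointify a Littlewood--Paley square function instead. This treats all variables at once and gives the whole range of finite exponents.

\begin{thm}\label{main}
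For $0<p<q<\infty$ there is $C=C(p,q)$ such that
\[
[f]\leq\|f\|_\Sigma\leq C^m[f]
\]
for all $m\geq1$, all $\HH$ and all families with $f_i\in\hall{p}(\T^m,\HH)$. Exponential growth is necessary: the best constant in the second inequality is at least $(\frac12+2^{p/q-2})^{-m/p}$.
\end{thm}

At the remaining endpoint, the answer depends on the number of variables.

\begin{thm}\label{endpoint}
Let $1\leq p<\infty$ and $q=\infty$. The inequality $\|f\|_\Sigma\lesssim_{p,m}[f]$, for finite families with $f_i\in\hall{p}(\T^m)$, is true if $m\leq2$ and false if $m\geq4$.
\end{thm}

The counterexample bears on an older question. The couple $(\hall{p}(\T^n),\hall{q}(\T^n))$ is $K$-closed in $(L^p,L^q)$ when $q<\infty$ (see Xu \cite{Xu}). Kislyakov and Xu \cite{KX} proved this for $q=\infty$ and $n=2$. The case $q=\infty$, $n\geq3$ is recorded as open in \cite{Bor}, and to our knowledge it has not been settled for any such $n$. Interpolation is known to fail on $\T^\N$ \cite{BM,And}. We show that four variables suffice.

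\begin{thm}\label{jones}
Let $n\geq4$. For no $0<p<\infty$ is $(\hall{p}(\T^n),\hall{\infty}(\T^n))$ $K$-closed in $(L^p,L^\infty)$. Moreover, there is a linear operator which is bounded on $\hall{1}(\T^n)$ and on $\hall{\infty}(\T^n)$, but not on $\hall{s}(\T^n)$ for any $1<s<\infty$.
\end{thm}

We do not settle the cases $m=3$ and $n=3$, nor the range $p<1$ in Theorem \ref{endpoint}.

The bound $C^m$ allows us to decompose all Hoeffding components together. Let $P_m$ be the projection onto the characters with $|\supp n|=m$, and let $T_\rho=\sum_{m\geq0}\rho^mP_m$. For $0<p\leq1$ and an analytic polynomial $f$ on $\T^\N$, put
\[
\tn{f}^p=\inf\sum_J\|g_J\|^p_{L^p(\T^J,L^2(\T^{\N\setminus J}))}.
\]
The infimum is over finite sums $f=\sum_Jg_J$, indexed by finite sets $J\subset\N$, in which $g_J$ is an analytic polynomial of mean zero in each $x_j$, $j\in J$.

\begin{thm}\label{whole}
For each $0<p\leq1$ there is $\rho>0$ such that every analytic polynomial $f$ on $\T^\N$ satisfies
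\[
\tn{T_\rho f}\leq\|f\|_p\leq\tn{f}.
\]
\end{thm}

Section 2 collects the tools, and Section 3 proves Theorem \ref{main}. Theorems \ref{endpoint} and \ref{jones} are proved in Section 4, where the counterexample can be read independently of the rest. Section 5 contains the proof of Theorem \ref{whole} and extends the interpolation theorem of \cite{Rz} to $0<p<2$.

Unless stated otherwise, $C$ and the constants implicit in $\lesssim$ and $\simeq$ depend only on the exponents. They may change from line to line.

\section{Theorems of Johnson--Schechtman and Littlewood--Paley for mixed norms}
The first lemma is the nonanalytic decomposition of \cite{RzJS}. We give a short proof which displays the constant and covers $q=\infty$.

\begin{lem}\label{real}
Let $0<p<q\leq\infty$ and let $u$ be a finite family of nonnegative continuous functions on $\T^m$. There is a measurable partition $(\Gamma_A)_{A\subseteq[1,m]}$ of $\Omega^m$ such that
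\[
\sum_A\|u\one_{\Gamma_A}\|_A^p\leq 8^m[u]^p .
\]
\end{lem}
\begin{proof}
Put $s=q/p$ and let $s'$ be the conjugate exponent. Choose $d$ so that $u_i=0$ for $i\notin[1,d]^m$. Consider the finite-dimensional space of families supported in $[1,d]^m$ and constant on the cubes of a grid. If the grid is fine enough, this space contains $U\geq u^p$ with $[U]_{1,s}\leq2[u]^p_{p,q}$. By duality in this space,
\begin{equation}\label{dual}
\min_{U=\sum v_A}\sum_A\|v_A\|_{L^1(\Omega^A,L^s(\Omega^B))}=\int_{\Omega^m}Uw
\end{equation}
for some $w\geq0$ with $\|w\|_{L^\infty(\Omega^A,L^{s'}(\Omega^B))}\leq1$ for every $A$.

Treat $\x$ as random and let $W=\sum_jw_j(\x_j)^{s'}$. Fix $i$ and group the indices $j$ according to the set $A=\{a:j_a=i_a\}$. Each group contributes at most $1$ to $\E(W\mid\x_i)$, so $\E(W\mid\x_i)\leq2^m$. H\"older's inequality and the conditional Jensen inequality give
\[
[U]_{1,s}\geq\sum_i\E\big(U_i(\x_i)w_i(\x_i)W^{-1/s'}\big)\geq2^{-m/s'}\int_{\Omega^m}Uw,
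\]
where terms with $w_i(\x_i)=0$ count as zero. Thus \eqref{dual} is at most $2^{m+1}[u]^p$.

Take minimizing functions $v_A$, and a partition such that $|v_A|=\max_{A'}|v_{A'}|$ on $\Gamma_A$. Then $u^p\one_{\Gamma_A}\leq2^m|v_A|$, and the lemma follows.
\end{proof}

Until the end of Section 3, we assume $0<p<q<\infty$ and put $r=\kappa/2$. Let $M$ be the Hardy--Littlewood maximal operator, with functions on $\T$ regarded as periodic functions on $\R$. We use two standard results. In the first, $\|f\|_{H^r(v)}$ is the $L^r(v)$ quasinorm of the nontangential maximal function of the Poisson integral of $f$.

\begin{thm}[{see Str\"omberg, Torchinsky \cite[Chapter XI]{ST}}]\label{mult}
Let $v$ be a weight on $\R$ with $Mv\leq Dv$. Let $\tau\in C^\infty(\R\setminus\{0\})$ satisfy $|\tau^{(j)}(t)|\leq c_j|t|^{-j}$ for all $j\geq0$. Then the Fourier multiplier with symbol $\tau$ maps $H^r(v)$ to $L^r(v)$, with norm bounded in terms of $r$, $D$ and $(c_j)$.
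\end{thm}

\begin{thm}[Fefferman, Stein \cite{FS}; see \cite{RdF2} for iterated norms]\label{fs}
Let $1<a,b,c<\infty$ and let $Z$ be a $\sigma$-finite measure space. Then $M$, acting in the first variable, is bounded on $L^a(\T,L^b(Z,\ell^c))$, with norm bounded in terms of $a,b,c$.
\end{thm}

Fix $\psi\in C_c^\infty(\frac12,2)$ with $\sum_{k\in\Z}\psi(2^{-k}t)=1$ for $t>0$. For $k\geq0$ let $\Delta_k$ be the multiplier on $\T$ with symbol $\psi(2^{-k}n)$. These symbols sum to $1$ at each $n\geq1$.

\begin{lem}\label{weighted}
Let $v$ be a weight on $\T$ with $Mv\leq Dv$. Let $f$ be an $\HH$-valued analytic polynomial of mean zero. Let $g_k$, $k\geq0$, be finitely many $\HH$-valued polynomials with spectra in $(2^{k-2},2^{k+2})$. Then
\begin{align}
\int_\T\Big(\sum_k|\Delta_kf|^2\Big)^{r/2}v&\lesssim_D\int_\T|f|^rv,\label{wa}\\
\int_\T\Big|\sum_kg_k\Big|^rv&\lesssim_D\int_\T\Big(\sum_k|g_k|^2\Big)^{r/2}v.\label{ws}
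\end{align}
\end{lem}
\begin{proof}
Fix $\chi\in C_c^\infty(0,\infty)$. Let $T$ be the multiplier, on $\R$ or on $\T$, whose symbol is a finite sum $\tau=\sum_k\pm\chi(2^{-k}\cdot)$. We claim that, uniformly over such sums,
\begin{equation}\label{wt}
\int_\T|Tf|^rv\lesssim_{D,\chi}\int_\T|f|^rv.
\end{equation}
We may assume that $f$ is scalar, by applying the scalar case to $\langle f,\gamma\rangle$ for a standard Gaussian vector $\gamma$ and averaging.

Take a nonzero Schwartz function $\eta$ with $\supp\widehat\eta\subseteq[-\frac12,\frac12]$, and put $f_\delta(x)=\eta(\delta x)f(x)$ for $0<\delta<1$. The Poisson integral of $f_\delta$ is bounded and analytic. By subharmonicity, its nontangential maximal function is at most $C(M|f_\delta|^{r/2})^{2/r}$. Since $M$ is bounded on $L^2(v)$, Theorem \ref{mult} gives
\[
\delta\int_\R|Tf_\delta|^rv\lesssim_{D,\chi}\delta\int_\R|f_\delta|^rv.
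\]
Here $Tf_\delta(x)=\sum_n\widehat f(n)e_n(x)\eta_{n,\delta}(\delta x)$ with $\widehat{\eta}_{n,\delta}(t)=\tau(n+\delta t)\widehat\eta(t)$. As $\delta\to0$, we have $\eta_{n,\delta}\to\tau(n)\eta$ in the Schwartz class. Also $\delta\int_\R|\eta(\delta x)|^rh(x)\dd x\to\|\eta\|_r^r\int_\T h$ for $h\in L^1(\T)$. Passing to the limit proves \eqref{wt}.

For \eqref{wa}, take $\chi=\psi$ and average over the signs, using the Khintchine--Kahane inequality. For \eqref{ws}, we may restrict $k$ to one residue class modulo $5$. Take $\chi\in C_c^\infty(\frac18,8)$ equal to $1$ on $[\frac14,4]$. The multiplier $\sum\varepsilon_k\chi(2^{-k}\cdot)$ sends $\sum\varepsilon_kg_k$ to $\sum g_k$, and we average again.
\end{proof}

Call a family \emph{admissible} if it is finite and consists of analytic polynomials of mean zero in each variable. For $k\in\{0,1,\ldots\}^m$ put $\Delta_k=\Delta_{k_1}\otimes\cdots\otimes\Delta_{k_m}$, and let $Sf=(\sum_k|\Delta_kf|^2)^{1/2}$. All operators act on each $f_i$ separately.

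\begin{prop}\label{LP}
Let $f$ be admissible. Let $g_k$ be finitely many admissible families with spectra in $\prod_j(2^{k_j-2},2^{k_j+2})$. Then, for every $A$,
\[
[Sf]\leq C^m[f],\qquad\Big\|\sum_kg_k\Big\|_A\leq C^m\Big\|\Big(\sum_k|g_k|^2\Big)^{1/2}\Big\|_A .
\]
\end{prop}
\begin{proof}
We use the extrapolation argument of Rubio de Francia \cite{RdF1}. For a $\sigma$-finite space $Z$, let $Y$ be one of
\[
Y_0=L^{p/r}(\Omega,L^{q/r}(Z)),\qquad Y_1=L^{q/r}(\Omega\times Z),\qquad Y_0+Y_1.
\]
By Theorem \ref{fs}, $M$ has norm at most some $D=D(p,q)$ on $Y_0^*$ and $Y_1^*$. The same is then true on $(Y_0+Y_1)^*=Y_0^*\cap Y_1^*$. A nonnegative $h$ in the unit ball of $Y^*$ is majorized by $v=\sum_{n\geq0}(2D)^{-n}M^nh$, and this function satisfies $Mv\leq2Dv$ and $\|v\|_{Y^*}\leq2$. Apply Lemma \ref{weighted} on each circle of $\Omega\times Z$, integrate, and take the supremum over $h$. For functions satisfying the assumptions of that lemma on each circle, we obtain
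\begin{align}
\Big\|\Big(\sum_k|\Delta_kf|^2\Big)^{r/2}\Big\|_Y&\lesssim\big\||f|^r\big\|_Y,\label{ya}\\
\Big\|\Big|\sum_kg_k\Big|^r\Big\|_Y&\lesssim\Big\|\Big(\sum_k|g_k|^2\Big)^{r/2}\Big\|_Y.\label{ys}
\end{align}

Take $Z=\N^{m-1}$. Suppose that $G\geq0$ is continuous on $\Omega\times Z$ and supported on finitely many circles. Then
\[
\|G^r\|_{Y_0+Y_1}\simeq\big[\,\|G\|_{\ell^q(Z)}\big]^r_{p,q},
\]
where the bracket has order one. Indeed, $\lesssim$ is Lemma \ref{real}, and $\gtrsim$ is \eqref{easy} for the exponents $p/r,q/r$. Now freeze all $x^{(l)}$ with $l\neq j$ in the definition of $[f]$, use \eqref{ya} with $Y=Y_0+Y_1$, and integrate the $p$-th powers. This shows that taking the Littlewood--Paley pieces in the $j$-th variable, as an $\ell^2(\HH)$-valued family, increases $[f]$ by at most a factor $C$. The constant does not depend on the Hilbert space, so $m$ such steps give the first inequality.

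For the second, apply \eqref{ys} in each variable in turn, enlarging the Hilbert space in the same way. If $j\in A$, freeze the other variables of $\Omega^A$ and use $Y_0$ with $Z=\Omega^B$. If $j\in B$, freeze the variables of $\Omega^A$ and use $Y_1$ with $Z=\Omega^{B\setminus\{j\}}$.
\end{proof}

\section{Decomposition theorem for $q<\infty$}
The idea is to partition $\Omega^m$ according to $Sf$, and then to assign each part of each Littlewood--Paley piece to the set that dominates it locally. Related uses of maximal functions are familiar from the work of Peetre \cite{Peetre} and of Frazier and Jawerth \cite{FJ}.

\begin{thm}\label{poly}
Every admissible family $f$ is a sum of admissible families $f^A$, $A\subseteq[1,m]$, such that $\|f^A\|_A\leq C^m[f]$, and $f^A_i=0$ whenever $f_i=0$.
\end{thm}
\begin{proof}
By Lemma \ref{real} and Proposition \ref{LP}, there is a partition $(\Gamma_A)$ with
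\begin{equation}\label{part}
\|\one_{\Gamma_A}Sf\|_A\leq C^m[f].
\end{equation}
For $\xi\in\T^m$, let $|\xi_j|$ be the distance from $\xi_j$ to $0$. Put $|k|=\sum_jk_j$ and
\[
\omega_k(\xi)=\prod_{j=1}^m(1+2^{k_j}|\xi_j|),\qquad\Phi_k=2^{|k|}\omega_k^{-2}.
\]
Then $\omega_k(\xi+\zeta)\leq\omega_k(\xi)\omega_k(\zeta)$ and $\int\Phi_k\leq2^m$. Moreover, $\Phi_k*h\leq C^mM_1\cdots M_mh$ for $h\geq0$, where $M_j$ acts in the $j$-th variable.

Choose $\widetilde\psi\in C_c^\infty(\frac14,4)$ equal to $1$ on $[\frac12,2]$, and let $\widehat{V}_k(n)=\prod_j\widetilde\psi(2^{-k_j}n_j)$. Then $V_k*\Delta_kf=\Delta_kf$, and Poisson summation gives
\begin{equation}\label{kernel}
|V_k|\leq C^m\Phi_k\,\omega_k^{-2/r}.
\end{equation}
Consider Peetre's maximal function $f_k^*(\xi)=\sup_\zeta|\Delta_kf(\zeta)|\,\omega_k(\xi-\zeta)^{-2/r}$. By \eqref{kernel} and submultiplicativity of $\omega_k$,
\begin{align*}
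f_k^*(\xi)&\leq C^m\int2^{|k|}\omega_k(\xi-\zeta)^{-2/r}|\Delta_kf(\zeta)|\dd\zeta\\
&\leq C^mf_k^*(\xi)^{1-r}\,(\Phi_k*|\Delta_kf|^r)(\xi).
\end{align*}
Since $f_k^*$ is finite, it follows that
\begin{equation}\label{peetre}
|\Delta_kf|^r\leq C^m\sum_A(u_k^A)^r,\qquad\text{where}\quad u_k^A=\big(\Phi_k*(\one_{\Gamma_A}|\Delta_kf|^r)\big)^{1/r}.
\end{equation}

For each $k$, take a measurable partition $(G_k^A)_A$ of $\Omega^m$ such that $u_k^A=\max_{A'}u_k^{A'}$ on $G_k^A$. Define
\[
g_k^A=V_k*(\one_{G_k^A}\Delta_kf),\qquad f^A=\sum_kg_k^A.
\]
These families are admissible and vanish at every index where $f$ does. Also $\sum_Af^A=\sum_k\Delta_kf=f$.

By \eqref{peetre}, $\one_{G_k^A}|\Delta_kf|\leq C^mu_k^A$. Submultiplicativity gives $u_k^A(\zeta)\leq\omega_k(\xi-\zeta)^{2/r}u_k^A(\xi)$. Together with \eqref{kernel}, these bounds yield $|g_k^A|\leq C^mu_k^A$ everywhere. Therefore, by Proposition \ref{LP},
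\begin{align*}
\|f^A\|_A^r&\leq C^m\Big\|\big(M_1\cdots M_m(\one_{\Gamma_A}|\Delta_kf|^r)\big)_k\Big\|_{L^{p/r}(\Omega^A,L^{q/r}(\Omega^B,\ell^{2/r}))}\\
&\leq C^m\|\one_{\Gamma_A}Sf\|_A^r .
\end{align*}
In the last step we applied Theorem \ref{fs} to each $M_j$, with $b=q/r$ and $c=2/r$, taking $a=p/r$ for $j\in A$ and $a=q/r$ for $j\in B$. Now \eqref{part} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A finite family of analytic polynomials becomes admissible after multiplication by $e_{(1,\ldots,1)}$. The summands given by Theorem \ref{poly} remain analytic after division by this character. This proves the inequality for such families.

If $[f]<\infty$, truncation of the index set followed by polynomial approximation gives $f=\sum_nf^{(n)}$, where the $f^{(n)}$ are finite families of analytic polynomials and $\sum_n[f^{(n)}]^\kappa\leq2[f]^\kappa$. Decompose each $f^{(n)}$ and sum over $n$. The $A$-th series converges in $\|\cdot\|_A$, and hence in $\hall{p}(\T^m,\HH)$ at every index. Thus $\|f\|_\Sigma\leq C^m[f]$.

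For the lower bound, let $\varphi$ be an outer function of modulus $1$ on $[0,\frac12]$ and $\varepsilon$ elsewhere. Put $f_i=\varphi^{\otimes m}$ for $i\in\{1,2\}^m$, and $f_i=0$ otherwise. The set $G=(\{1,2\}\times[0,\frac12])^m$ is a product of sets of measure one, so $\|g\|_{L^p(G)}\leq\|g\|_A$ for all $g$ and $A$. Hence $\|f\|_\Sigma\geq\|f\|_{L^p(G)}=1$. On the other hand, $[f]^p\to(\frac12+\frac142^{p/q})^m$ as $\varepsilon\to0$.
\end{proof}

\section{The case $q=\infty$ and the theorem of Jones}
In two variables we can rely on the following result.

\begin{thm}[Kislyakov, Xu \cite{KX}]\label{kx}
For $1\leq p<\infty$, the couple $(\hall{p}(\T^2),\hall{\infty}(\T^2))$ is $K$-closed in $(L^p(\T^2),L^\infty(\T^2))$.
\end{thm}

We localize it by an analytic partition of unity, a device going back to Bourgain \cite{BourgainActa}. Weighted forms of Theorem \ref{kx} can be found in \cite{Kis,Bor}.

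\begin{proof}[Proof of Theorem \ref{endpoint} for $m\leq2$]
We may assume that $f$ consists of polynomials, since a small error in $L^p$ can be put into the summand $A=[1,m]$. For $m=1$, combine Lemma \ref{real} with the $K$-closedness of $(H^p(\T),H^\infty(\T))$.

Let $m=2$ and $[f]=1$. We consider only the finitely many indices $i,j$ that occur in $f$. Lemma \ref{real} gives a constant $\lambda$ and bounded nonnegative functions $a_i,b_j,c_{i,j}$ such that, almost everywhere,
\begin{gather*}
|f_{i,j}(\xi,\upsilon)|\leq\max(\lambda,a_i(\xi),b_j(\upsilon))+c_{i,j}(\xi,\upsilon),\\
\lambda^p+\sum_i\|a_i\|_p^p+\sum_j\|b_j\|_p^p+\sum_{i,j}\|c_{i,j}\|_p^p\lesssim1.
\end{gather*}
Adding a small constant, we make $\lambda,a_i,b_j$ bounded away from zero. With $\mathfrak H$ the Hilbert transform, put
\[
\alpha_i=\big(a_i^{1/2}+\mathrm{i}\mathfrak H(a_i^{1/2})\big)^{1/2}.
\]
This function is analytic and takes values in the sector $|\arg z|<\pi/4$. It satisfies $|\alpha_i|^4\geq a_i$, and $\|\alpha_i^4\|_p\lesssim\|a_i\|_p$ by the theorem of M.~Riesz in $L^{2p}$. Construct $\beta_j$ from $b_j$ in the same way.

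Fix $i,j$ and drop them from the notation. The analytic function $\omega=\lambda^{1/4}+\alpha(\xi)+\beta(\upsilon)$ takes values in the same sector, and $|\omega|\simeq\lambda^{1/4}+|\alpha|+|\beta|$. In particular, $|f|\leq C|\omega|^4+c$. On the sector, define
\[
\phi(z)=\frac{z^5}{(1+z)^{10}},\qquad
\theta(z)=\frac{c_0}{\phi(z)}\int_z^{2z}\phi(t)^2\frac{\mathrm{d}t}t,\qquad
\frac1{c_0}=\int_0^\infty\phi(t)^2\frac{\mathrm{d}t}t .
\]
Both functions are $O(\min(|z|,|z|^{-1})^5)$. The functions $\phi_n=\phi(2^{-n}\omega)$ and $\theta_n=\theta(2^{-n}\omega)$ belong to $\hall{\infty}(\T^2)$, and $\sum_{n\in\Z}\phi_n\theta_n=1$ by Cauchy's theorem.

We have $|f\phi_n|\leq C2^{4n}+c|\phi_n|$. Theorem \ref{kx} therefore gives an analytic splitting $f\phi_n=g_n+h_n$ with $\|g_n\|_\infty\lesssim2^{4n}$ and $\|h_n\|_p\lesssim\|c\phi_n\|_p$. Then
\[
\sum_n|g_n\theta_n|\lesssim|\omega|^4,\qquad
\Big\|\sum_n|h_n\theta_n|\Big\|_p^p\lesssim\sum_n\|h_n\|_p^p\lesssim\|c\|_p^p .
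\]
So the series $g=\sum g_n\theta_n$ and $h=\sum h_n\theta_n$ converge in $\hall{p}(\T^2)$, and $f=g+h$.

In every monomial of degree $10$ in $\lambda^{1/4},\alpha,\beta$, one of the exponents is at least $4$. Hence $\omega^{10}=\lambda Q_0+\alpha^4Q_1+\beta^4Q_2$, where the $Q_l$ are homogeneous polynomials of degree $6$ in these three quantities. The functions $R_l=gQ_l\omega^{-10}$ are analytic and bounded by a constant. The required decomposition is
\[
f^\emptyset=\lambda R_0,\qquad f^{\{1\}}=\alpha^4R_1,\qquad f^{\{2\}}=\beta^4R_2,\qquad f^{\{1,2\}}=h.\qedhere
\]
\end{proof}

The negative results come from a single sequence of polynomials. Its construction uses a Riesz-type product whose frequencies increase in one direction and decrease in another. Products of this kind were used by Hal\'asz \cite{Halasz} in discrepancy theory and by Temlyakov \cite{Tem} for hyperbolic crosses. Write $x=(x_1,x')\in\T\times\T^{n-1}$ and $\langle g,F\rangle=\int g\overline F$.

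\begin{prop}\label{example}
Let $n\geq4$ and $N\geq2$. There is an analytic polynomial $F$ on $\T^n$ such that, with absolute constants $C,c>0$:
\begin{enumerate}
\item[(a)] $\frac23\leq\|F\|_2^2\leq1$;
\item[(b)] $|\langle g,F\rangle|\leq N^{-1/2}\int\|g(\cdot,x')\|_\infty\dd x'$ for all $g\in\hall{1}(\T^n)$;
\item[(c)] $|\langle g,F\rangle|\leq C\|g\|_1$ for all $g\in\hall{1}(\T^n)$;
\item[(d)] $\int\exp(c|F|)\leq C$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\mathcal K_N=\sum_{|l|<N}(1-|l|/N)e_l$ be the Fej\'er kernel. It satisfies $0\leq\mathcal K_N\leq N$ and $\frac23N\leq\|\mathcal K_N\|_2^2\leq N$. Put $R=4N$. For $1\leq j\leq N$ define
\[
\lambda_j=(R^j,-R^j,R^{N-j},-R^{N-j}),\qquad\gamma_j=N(R^j,R^j,R^{N-j},R^{N-j}),
\]
with zeros in any further coordinates. Set
\[
F_j(x)=\frac1Ne_{\gamma_j}(x)\,\mathcal K_N(\langle\lambda_j,x\rangle),\qquad F=\sum_{j=1}^NF_j .
\]
Each $F_j$ is analytic and $|F_j|\leq1$. Its frequencies in $x_1$ are the numbers $(N+l)R^j$ with $|l|<N$. These are distinct multiples of $R^j$ lying in $[R^j,R^{j+1})$. So for each $x'$ the functions $F_j(\cdot,x')$ are orthogonal, with squared norms $\|\mathcal K_N\|_2^2/N^2$. This proves (a).

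For (b), put
\[
\nu(x)=\prod_{k=1}^N\mathcal K_N(\langle\lambda_k,x\rangle),\qquad\sigma=\sum_{j=1}^Ne_{\gamma_j},\qquad\mu=\frac{\nu\sigma}N.
\]
We claim that $F$ is the orthogonal projection of $\mu$ onto $\hall{2}$. Expanding $e_{\gamma_j}\nu$, we get terms with frequencies $\gamma_j+\sum_kl_k\lambda_k$, where $|l_k|<N$. Such a frequency has nonnegative coordinates if and only if
\begin{equation}\label{box}
\Big|\sum_kl_kR^k\Big|\leq NR^j\qquad\text{and}\qquad\Big|\sum_kl_kR^{N-k}\Big|\leq NR^{N-j}.
\end{equation}
If $t$ is the largest index with $l_t\neq0$, then
\[
\Big|\sum_kl_kR^k\Big|\geq R^t-\frac{NR^t}{R-1}>\frac{R^t}2=2NR^{t-1}.
\]
Thus the first condition in \eqref{box} forces $l_k=0$ for $k>j$. In the same way, the second forces $l_k=0$ for $k<j$. The terms with $l_k=0$ for all $k\neq j$ satisfy \eqref{box} and add up to $NF_j$. This proves the claim, and so $\langle g,F\rangle=\langle g,\mu\rangle$ for $g\in\hall{1}$.

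A sum $\sum_kc_kR^k$ with integers $|c_k|<R$ vanishes only if all $c_k$ do. Looking at the frequencies in $x_1$, we deduce that $\int\nu\dd x_1=1$. We also get $\int\nu e_{\gamma_j-\gamma_{j'}}\dd x_1=0$ for $j\neq j'$, because there all $|c_k|<2N$ and $c_j=l_j+N\neq0$. Consequently $\int\nu|\sigma|^2\dd x_1=N$. Since $\nu\geq0$, the Cauchy--Schwarz inequality gives
\[
\int_\T|\mu(x_1,x')|\dd x_1\leq N^{-1/2}\qquad\text{for every }x',
\]
which proves (b).

Finally, fix $x'$. We show that $F(\cdot,x')$ has BMO norm bounded by an absolute constant. Let $I$ be an arc, and choose $k\geq0$ with $R^{-k-1}<|I|\leq R^{-k}$. The sum $\sum_{j>k}F_j$ has period $R^{-k-1}$ and $L^2(\T)$ norm at most $1$, so its mean square over $I$ is at most $2$. The term $F_k$, if present, is bounded by $1$. By Bernstein's inequality, the oscillation of $\sum_{j<k}F_j$ on $I$ is at most $2\pi\sum_{j<k}R^{j+1-k}\leq4\pi$. This gives the BMO bound.

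Since $F(\cdot,x')$ has mean zero, Fefferman's $H^1$--BMO inequality and the John--Nirenberg inequality \cite[Chapter VI]{Garnett} give (c) and (d) on each circle. It remains to integrate over $x'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{endpoint} for $m\geq4$]
Take $F$ from Proposition \ref{example} with $n=m$, and let $L=\lceil N^{p/2}\rceil$. Put $f_i=F$ for $i=(l,1,\ldots,1)$ with $l\leq L$, and $f_i=0$ otherwise. By (d),
\[
[f]_{p,\infty}\leq[f]_{2p,2p}=L^{1/(2p)}\|F\|_{2p}\lesssim N^{1/4}.
\]
Given an analytic decomposition $f=\sum_Af^A$, let $g^A=L^{-1}\sum_{l\leq L}f^A_{l,1,\ldots,1}$. Then $F=\sum_Ag^A$. If $1\in A$, H\"older's inequality gives
\[
\|g^A\|_1\leq L^{-1/p}\|f^A\|_A\leq N^{-1/2}\|f^A\|_A.
\]
If $1\notin A$, then $\int\|g^A(\cdot,x')\|_\infty\dd x'\leq\|f^A\|_A$. By (a), (b) and (c),
\[
\frac23\leq\sum_A|\langle g^A,F\rangle|\lesssim N^{-1/2}\sum_A\|f^A\|_A .
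\]
Thus $\|f\|_\Sigma\gtrsim N^{1/2}$, and $\|f\|_\Sigma/[f]\to\infty$ as $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{jones}]
Suppose that the couple is $K$-closed. Cut $F$ at a height $t\geq1$. By (d), we get an analytic splitting $F=a+b$ with $\|a\|_p\leq C\exp(-ct)$ and $\|b\|_\infty\leq Ct$, where $C,c>0$ do not depend on $N$ or $t$. Also $\|a\|_4\leq\|F\|_4+\|b\|_\infty\leq Ct$. By H\"older's inequality, we can fix $t$, independently of $N$, so that $\|a\|_2\leq\frac13$. Then (a) and (b) give
\[
\tfrac23\leq|\langle a,F\rangle|+|\langle b,F\rangle|\leq\tfrac13+CtN^{-1/2},
\]
which is false for large $N$.

For the second assertion we use operators of rank one, as is done on $\T^\N$ in \cite{And}. Let $\mathcal B$ be the Banach space of operators bounded on both $\hall{1}$ and $\hall{\infty}$, normed by the larger of the two operator norms. Put $d=\lfloor N^{1/2}\rfloor$, $\varphi_N(x)=e_d(x_1)\mathcal K_d(x_1)$ and
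\[
Q_Ng=\langle g,F\rangle\varphi_N .
\]
Since $\|\varphi_N\|_1=1$ and $\|\varphi_N\|_\infty=d$, (b) and (c) show that $(Q_N)$ is bounded in $\mathcal B$. For each $k\in\N$, the norms $\|F\|_k$ stay bounded as $N\to\infty$, whereas
\[
\|Q_NF\|_{1+1/k}\geq\tfrac23\|\varphi_N\|_{1+1/k}\to\infty .
\]
Hence the closed, convex, symmetric set
\[
\mathcal B_k=\{Q\in\mathcal B:\|Qg\|_{1+1/k}\leq k\|g\|_k\text{ for all }g\in\hall{\infty}\}
\]
contains no ball about $0$, and so has empty interior. By Baire's theorem, some $Q\in\mathcal B$ lies in no $\mathcal B_k$. If $Q$ were bounded on $\hall{s}$ for some $1<s<\infty$, it would belong to $\mathcal B_k$ for all large $k$.
\end{proof}

\section{Decomposition of $\hall{p}(\T^\N)$ and interpolation of $X^p_m$}
In this section $0<p<2$ and $q=2$. For an analytic polynomial $f$ on $\T^\N$, there is a unique admissible family $D_mf$, supported on increasing tuples, such that
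\[
P_mf(x)=\sum_{i_1<\ldots<i_m}(D_mf)_i(x_{i_1},\ldots,x_{i_m}).
\]
Conversely, an admissible family $g$ supported on increasing tuples defines a polynomial $\widetilde g$ by this sum.

For $p=1$, the next proposition is in essence contained in the work of Rzeszut and Wojciechowski \cite{RW}. It rests there on the square function theorem for Hardy martingales \cite{BourgainEmb,Garling} and on Zinn's decoupling inequality \cite{Zinn}. We include the standard arguments which give both ingredients for $p<1$ as well; for decoupling, compare \cite{Hit}.

\begin{prop}\label{hoeff}
Every $\HH$-valued analytic polynomial $f$ on $\T^\N$ satisfies
\[
C^{-m}\|P_mf\|_p\leq[D_mf]\leq C^m\|f\|_p .
\]
\end{prop}
\begin{proof}
Write $f=\sum_{n\geq0}d_n$, where $d_0=\int f$ and $d_n$ collects the characters whose last variable is $x_n$. Suppose first that $f$ is scalar, and extend it to the polydisc. Starting from the origin, run independent planar Brownian motions in the coordinates, one after another, each until it reaches the circle.

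Along this path $f$ is a continuous martingale, and $|f|^{p/2}$ is a submartingale. By the inequalities of Doob and Burkholder--Davis--Gundy, $\|f\|_p^p\simeq\E(|d_0|^2+V)^{p/2}$, where $V$ is the total quadratic variation. Only $d_n$ changes while the $n$-th coordinate moves. So $V$ is unaffected by changing the signs of the $d_n$, and $\|\sum\pm d_n\|_p\simeq\|f\|_p$. Gaussian averaging extends this to $\HH$-valued $f$. Averaging over signs then gives
\begin{equation}\label{sq}
\|f\|_p\simeq\Big\|\Big(\sum_{n\geq0}|d_n|^2\Big)^{1/2}\Big\|_p .
\end{equation}

For $n\geq1$, put $a_n=|d_n(x_{<n},x_n)|^2$ and $a'_n=|d_n(x_{<n},y_n)|^2$. These have the same conditional distribution given $(x_{<n},y_{<n})$. Fix $t>0$ and replace them by their minima with $t$, which changes neither $\min(\sum a_n,t)$ nor $\min(\sum a_n',t)$. Let $\tau$ be the first $n$ with $\sum_{k\leq n}a'_k\geq t$. Since $\E\sum_{n\leq\tau}a_n=\E\sum_{n\leq\tau}a_n'$, we have
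\[
\E\min\Big(\sum a_n,t\Big)\leq\E\sum_{n\leq\tau}a'_n+t\,\mathbb P(\tau<\infty)\leq3\,\E\min\Big(\sum a'_n,t\Big).
\]
The roles of $a$ and $a'$ can be exchanged. Integration against $t^{p/2-2}\dd t$ gives $\E(\sum a_n)^{p/2}\simeq\E(\sum a_n')^{p/2}$.

For fixed $y$, the function $F_y(x)=(d_n(x_{<n},y_n))_{n\geq1}$ is an $\ell^2(\HH)$-valued analytic polynomial. By the above and \eqref{sq}, $\int\|F_y\|_p^p\dd y\lesssim\|f\|_p^p$, and the reverse inequality holds if $d_0=0$. Directly from the definitions,
\[
[D_mf]^p=\int[D_{m-1}F_y]^p\dd y,
\]
where $[D_0f]$ means $|\int f|$. As $|\int f|\leq\|f\|_p$ by subharmonicity, induction gives the second inequality of the proposition. If $f=P_mf$ with $m\geq1$, then $d_0=0$ and $F_y=P_{m-1}F_y$, so induction also gives the first.
\end{proof}

In particular, $P_m$ has norm at most $C^m$ on $\hall{p}(\T^\N)$, also for $p<1$. By Theorem \ref{main}, the quasinorms $\|f\|_p$ and $\|D_mf\|_\Sigma$ agree up to a factor $C^m$ on polynomials in $X_m^p$.

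For a family $h$ supported in $[1,d]^m$, let $h^{[N]}$ consist of $N$ copies of $h$, with indices shifted by $(ld,\ldots,ld)$ for $0\leq l<N$.

\begin{lem}\label{blocks}
Let $h$ be admissible and suppose that $[h^{[N]}]\leq\lambda$, where $\lambda>0$. Then $h=\sum_Ah^A$, where the $h^A$ are admissible, vanish at every index where $h$ does, and satisfy
\[
\|h^\emptyset\|_\emptyset\leq C^m\lambda N^{-1/2},\qquad\|h^A\|_A\leq C^m\lambda N^{-1/p}\quad(A\neq\emptyset).
\]
\end{lem}
\begin{proof}
By homogeneity, let $\lambda=1$. Write $h^{[N]}=\sum g^A$ as in Theorem \ref{poly}, and let $g^{A,l}$ be the $l$-th block of $g^A$, shifted back. For $A\neq\emptyset$, the index $i_A$ determines the block. Therefore
\[
\sum_{l}\Big(\|g^{\emptyset,l}\|_\emptyset^2+\sum_{A\neq\emptyset}\|g^{A,l}\|_A^p\Big)=\|g^\emptyset\|_\emptyset^2+\sum_{A\neq\emptyset}\|g^A\|_A^p\leq C^m .
\]
Take $h^A=g^{A,l}$, where $l$ gives the smallest term.
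\end{proof}

\begin{proof}[Proof of Theorem \ref{whole}]
The second inequality follows from Jensen's inequality and subadditivity of $\|\cdot\|_p^p$. For the first, note that $\tn{\cdot}^p$ is subadditive too.

Let $g$ be a scalar admissible family supported on increasing tuples. For fixed $i_A$, put $J=\{i_a:a\in A\}$ and $g_J=\sum_{i_B}g_i(x_{i_1},\ldots,x_{i_m})$. For fixed $x_J$, the terms of this sum are orthogonal in $L^2(\T^{\N\setminus J})$. Hence
\begin{equation}\label{assemble}
\tn{\widetilde g}\leq\|g\|_A\qquad\text{for every }A.
\end{equation}
Together with Theorem \ref{poly} and Proposition \ref{hoeff}, this gives $\tn{P_mf}\leq C^m\|f\|_p$.

If $|\int f|^p\leq\frac12\|f\|_p^p$, then for small $\rho$,
\[
\tn{T_\rho f}^p\leq\Big(\frac12+\sum_{m\geq1}(C\rho)^{mp}\Big)\|f\|_p^p\leq\|f\|_p^p .
\]

Otherwise, normalize $\int f=1$, so that $1\leq\|f\|_p^p<2$. Take any $\varepsilon\in(0,1]$ with $\|f\|_p^p\leq1+\varepsilon$, and let $N=\lceil1/\varepsilon\rceil$. The product $f^{\otimes N}$ of copies of $f$ in consecutive blocks of variables satisfies $\|f^{\otimes N}\|_p^p\leq\exp(2)$. On tuples contained in one block, $D_m(f^{\otimes N})$ coincides with $(D_mf)^{[N]}$. Thus $[(D_mf)^{[N]}]\leq C^m$ for $m\geq1$.

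By Lemma \ref{blocks} and \eqref{assemble}, $P_mf=a_m+b_m$ with polynomials $a_m,b_m\in X^2_m$ such that $\|a_m\|_2^2+\tn{b_m}^p\leq C^m\varepsilon$. The functions $1,a_1,a_2,\ldots$ are orthogonal. Assigning $1+\sum\rho^ma_m$ to $J=\emptyset$, we get
\[
\tn{T_\rho f}^p\leq\Big(1+\varepsilon\sum_{m\geq1}C^m\rho^{2m}\Big)^{p/2}+\varepsilon\sum_{m\geq1}C^m\rho^{pm}\leq1+\varepsilon
\]
when $\rho$ is small in terms of $p$. Now let $\varepsilon$ decrease to $\|f\|_p^p-1$.
\end{proof}

Let $X_m^p(\ell^s)$ be the closure in $L^p(\ell^s)$ of finite sequences of polynomials from $X^p_m$. Part (ii) of the last theorem was obtained in \cite{Rz} for $p=1$, with an unspecified dependence on $m$. We borrow from there the idea of treating the sequence index as an extra variable.

\begin{thm}
Let $0<p<2$ and $m\geq1$. With constants at most $C^m$,
\begin{enumerate}
\item[(i)] $(X_m^p,X_m^2)$ is $K$-closed in $(L^p,L^2)$;
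\item[(ii)] $(X_m^p(\ell^p),X_m^p(\ell^2))$ is $K$-closed in $(L^p(\ell^p),L^p(\ell^2))$.
\end{enumerate}
\end{thm}
\begin{proof}
In each couple one space contains the other, and an approximation error can be placed in the larger one. So it suffices to split polynomials $f$, with finitely many coordinates in (ii).

(i) Let $f=g+h$ with $\|g\|_p+t\|h\|_2\leq1$. For $t\geq1$, the splitting $f=f+0$ works. For $t<1$, choose $N\in\N$ with $N^{1/2-1/p}\simeq t$. The $\ell^2$-valued polynomial formed by $N$ copies of $f$ in consecutive blocks has $L^p$ quasinorm at most
\[
C(N^{1/p}\|g\|_p+N^{1/2}\|h\|_2)\lesssim N^{1/p}.
\]
By Proposition \ref{hoeff}, $[(D_mf)^{[N]}]\leq C^mN^{1/p}$. Lemma \ref{blocks}, followed by \eqref{easy} and Proposition \ref{hoeff}, gives $f=b+a$ with $b\in X_m^p$, $a\in X_m^2$, $\|b\|_p\leq C^m$ and $\|a\|_2\leq C^m/t$.

(ii) Let $f=(f^l)_{l\leq L}=g+h$ with $\|g\|_{L^p(\ell^p)}+t\|h\|_{L^p(\ell^2)}\leq1$. For $t\leq1$, use $f=0+f$. For $t>1$, take an arc $I$ of length $\delta$, where $\delta^{1/2-1/p}=t$. Choose a trigonometric polynomial $\varphi$ with $|\varphi|\geq1$ on $I$, $\|\varphi\|_p^p\leq2\delta$ and $\|\varphi\|_2^2\leq2\delta$. Multiplying by a character, we make it analytic with mean zero.

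The family $u_{i,l}=(D_mf^l)_i\otimes\varphi$ in $m+1$ variables is admissible. By Proposition \ref{hoeff},
\begin{align*}
[u]^p&\leq C^m\iint\Big(\sum_l|f^l(x)\varphi(y_l)|^2\Big)^{p/2}\dd x\dd y\\
&\leq C^m\big(\delta\|g\|_{L^p(\ell^p)}^p+\delta^{p/2}\|h\|_{L^p(\ell^2)}^p\big)\leq C^m\delta .
\end{align*}
Write $u=\sum_{A\subseteq[1,m+1]}u^A$ as in Theorem \ref{poly}. For $y\in I^L$, let $f_y^A$ be the sequence of polynomials whose $l$-th entry has kernels $u^A_{i,l}(\cdot,y_l)/\varphi(y_l)$. Then $f=\sum_Af_y^A$ for every such $y$.

Average over $y\in I^L$ and use Proposition \ref{hoeff} with \eqref{easy}. If $m+1\in A$, we apply them to each coordinate. If $m+1\notin A$, we apply them with values in $\ell^2$ and then use Jensen's inequality. This gives, respectively,
\begin{align*}
\E_y\|f_y^A\|_{L^p(\ell^p)}^p&\leq C^m\delta^{-1}\|u^A\|_A^p\leq C^m,\\
\E_y\|f_y^A\|_{L^p(\ell^2)}^p&\leq C^m\delta^{-p/2}\|u^A\|_A^p\leq C^mt^{-p}.
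\end{align*}
After enlarging $C$, a single $y$ satisfies all $2^{m+1}$ bounds. Summing the two groups of terms separately yields the required splitting.
\end{proof}

\end{document}
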